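\documentclass{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Cubic NLS with a potential below $L^2$]{Global well-posedness below $L^2$\\ for the cubic NLS with an external potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focusing and defocusing cubic Schr\"odinger equations on the line with an external potential $V(t,x)$ are globally well-posed in $H^s(\R)$ for all $-1/4<s<0$ and data of any size. The potential need only be bounded and exponentially decaying in $x$; it may be large, rough, complex, and time-dependent. In negative Sobolev spaces, well-posedness was previously known only in the completely integrable case. The main step is to show that rough solutions depend in a Lipschitz fashion on a localized force. For this estimate the exponent $-1/4$ cannot be lowered. We also obtain a priori bounds and equicontinuity for all $-1/2<s<0$.
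\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the one-dimensional Gross--Pitaevskii equation
\begin{equation}\tag{GP}\label{GP}
i\partial_tq+\partial_x^2q=2\nu|q|^2q+V(t,x)q,
\end{equation}
which we will analyze by way of the forced equation
\begin{equation}\tag{NLS$_F$}\label{NLSF}
i\partial_tq+\partial_x^2q=2\nu|q|^2q+F(t,x).
\end{equation}
The equations are defocusing if $\nu=1$ and focusing if $\nu=-1$. We write (NLS) for the case $V=F=0$. Our only assumption on the potential is that $V:\R^2\to\C$ is measurable and
\begin{equation}\label{V}
|V(t,x)|\leq Le^{-\mu|x|}\qtq{for some} L,\mu>0.
\end{equation}

Both equations are globally well-posed in $L^2(\R)$ by contraction mapping. That method cannot work in $H^s(\R)$ with $s<0$, even for (NLS). Nevertheless, (NLS) is well-posed for all $s>-\frac12$, as Harrop-Griffiths, Killip, and Vi\c{s}an \cite{HKV} proved using its complete integrability. We ask whether well-posedness below $L^2$ survives when a potential destroys this structure. The first requirement is control of the norm.

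\begin{theorem}\label{T:bounds}
Let $-\frac12<s<0$ and assume \eqref{V}. There is $C=C(s,L,\mu)$ so that the solution to \eqref{GP} with initial data $q_0\in L^2(\R)$ obeys
\begin{equation}\label{apriori}
\|q(t)\|_{H^s}\leq Ce^{C|t|}\bigl(1+\|q_0\|_{H^s}\bigr)^{\frac{2|s|}{1+2s}}\|q_0\|_{H^s}.
\end{equation}
If $q_0\in L^2$ ranges over a bounded and equicontinuous subset of $H^s(\R)$ and $t$ over a bounded interval, then $q(t)$ also ranges over a bounded and equicontinuous subset of $H^s(\R)$.
\end{theorem}

Estimates of this kind lead to compactness. They do not show that different approximations of the same rough data have the same limit. This is our main result.

\begin{theorem}\label{T:main}
Let $-\frac14<s<0$ and assume \eqref{V}. Then \eqref{GP} is globally well-posed in $H^s(\R)$. Precisely, for each $T>0$ the map $q_0\mapsto q$, defined initially on $L^2(\R)$, has a unique continuous extension
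$$
H^s(\R)\longrightarrow C\bigl([-T,T];H^s(\R)\bigr).
$$
The resulting solutions belong to $L^3_{\mathrm{loc}}(\R^2)$ and satisfy \eqref{GP} as distributions.
\end{theorem}

The proof rests on the fact that rough solutions depend far better on a localized force than they do on their initial data. Let $q[q_0,F]$ denote the solution to \eqref{NLSF} with initial data $q_0$.

\begin{theorem}\label{T:force}
Let $-\frac14<s<0$ and $A>0$. There is $T>0$, and for each $R\geq1$ a constant $C$, so that
\begin{equation}\label{Lip}
\bigl\|q[q_0,F_1]-q[q_0,F_0]\bigr\|_{L^\infty([0,T];L^2(-R,R))}\leq C\|F_1-F_0\|_{L^1([0,T];L^2)}
\end{equation}
whenever $q_0\in L^2$, the forces $F_0,F_1$ vanish for $|x|\geq R$, and $\|q_0\|_{H^s}+\|F_j\|_{L^1_tL^2_x}\leq A$. If instead $-\frac12<s<-\frac14$, then this assertion is false for every choice of $A$, $T$, $R$, and $C$.
\end{theorem}

The last statement shows that $s=-\frac14$ is the limit of our approach. We do not decide whether Theorem~\ref{T:main} itself holds for $-\frac12<s\leq-\frac14$, or for more slowly decaying potentials. As in \cite{HKV}, uniqueness refers to limits of regular solutions.

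\subsection{Prior work}
Global well-posedness of (NLS) in $L^2$ is due to Tsutsumi \cite{Tsutsumi}, and his argument allows any bounded potential. There is a large literature on \eqref{GP} with decaying potentials; see \cite{GPR} and its references. To our knowledge, $s\geq0$ has remained the best range of well-posedness for this equation.

For $s<0$, the (NLS) flow is not uniformly continuous on bounded subsets of $H^s$; see \cite{CCT03,KPV}. Contraction arguments do reach Fourier--Lebesgue and modulation spaces that scale like negative Sobolev spaces \cite{Grunrock,Guo}, but these contain no $H^s$ with $s<0$.

A priori bounds and weak solutions for (NLS) in negative Sobolev spaces were first obtained, without integrability, by Christ--Colliander--Tao \cite{CCT08} and Koch--Tataru \cite{KT07,KT12}; the last of these papers reaches $s=-\frac14$. Uniqueness and continuous dependence were left open. Conserved quantities controlling every $H^s$ norm with $s>-\frac12$ were then found in \cite{KVZ,KT18}. Finally, \cite{HKV} proved well-posedness in this range by the method of commuting flows introduced in \cite{KV}. That method approximates (NLS) by flows that commute with it, and these do not commute with \eqref{GP}.

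For non-integrable equations, the closest result is that of Ifrim, Martinez, and Tataru \cite{IMT}. For a class of translation-invariant defocusing cubic nonlinearities, they prove global $H^s$ and dispersive bounds, $-\frac12<s<0$, for $L^2$ data that is small in $H^s$. They point out that no local well-posedness theory in $H^s$ is available for their equations outside the integrable case. A similar obstacle appears in Shan's work \cite{Shan} on the damped and forced KdV equation in $H^{-1}$, where the conserved quantities of KdV yield bounds and compactness, but not uniqueness. Theorem~\ref{T:main} supplies uniqueness and continuous dependence for the perturbations \eqref{GP}. It does not cover the equations of \cite{IMT}, whose departure from (NLS) is not localized in space.

\subsection{Methods}
We work with the Weyl function $m$ of the Zakharov--Shabat system \cite{ZS}, which is constructed in Section~\ref{S:prelim}. In Section~\ref{S:bounds} we follow the associated conservation laws under \eqref{NLSF} and obtain a priori bounds, local smoothing, and tightness. For $F=0$, such results are due to \cite{HKV,KVZ,KT18}. Strichartz estimates on frequency-dependent time intervals, as in \cite{BGT,KTz}, then place $q$ in $L^2_tL^\infty_{x,\mathrm{loc}}$ when $s>-\frac14$.

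The new ingredient is in Section~\ref{S:force}. Let $w$ be the derivative of the solution with respect to a force supported in $[-R,R]$. The $L^2_tL^\infty_{x,\mathrm{loc}}$ bound limits the growth of the mass of $w$ inside this interval. The danger is that $w$ leaves the interval, is amplified by the rough background, and returns. However, outside the interval the equation is exactly (NLS). There, the variation of the fundamental matrix of the Lax pair is an entire function of the spectral parameter $z$. We estimate it on two curves along which $\Im z$, which plays the role of a Galilei boost, ranges over all frequencies. The Phragm\'en--Lindel\"of principle and Cauchy's formula then show that the incoming part of $w$ gains half a derivative. This is precisely what is needed to bound the flux of mass into the interval. The argument is a quantitative relative of the global relation for half-line problems \cite{FIS} and of Bennewitz's proof of the Borg--Marchenko theorem \cite{Bennewitz}.

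In Section~\ref{S:gwp} we use this estimate to replace a force by finitely many instantaneous kicks, between which the theorem of \cite{HKV} applies. This gives convergence locally in space. We upgrade it to $H^s$ by means of tightness and equicontinuity; for this use of equicontinuity, see \cite{HKVZ,HKV,KV}. A fixed point argument for $F=Vq$ and a truncation of $V$ complete the proof.

\subsection{Notation}
Throughout, $-\frac12<s<0$ is fixed, implicit constants may depend on $s$, and
$$
\sigma:=s+\tfrac12,\qquad \gamma:=s+\tfrac14,\qquad f^*:=\nu\bar f,\qquad r:=q^*.
$$
The Fourier transform is unitary, with kernel $(2\pi)^{-1/2}e^{-i\xi x}$. For $\kappa\geq1$ we set
$$
\|f\|_{H^\tau_\kappa}^2:=\int(\kappa^2+\xi^2)^\tau|\widehat f(\xi)|^2\,d\xi
$$
and $H^\tau:=H^\tau_1$. Unless indicated otherwise, norms in time are taken over $[0,T]$. We will use two uniformly local norms:
$$
\|f\|_S:=\sup_{y\in\R}\|f\|_{L^2_tL^2_x([y,y+1])},\qquad \|f\|_Y:=\sup_{y\in\R}\|f\|_{L^2_tL^\infty_x([y,y+1])}.
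$$
By Minkowski's inequality, convolution in $x$ with a finite measure is bounded on $S$, with norm at most the total variation of the measure.

\section{Preliminaries}\label{S:prelim}

\subsection{Known well-posedness results}\label{SS:known}
We take for granted the following standard consequences of the Strichartz estimates; cf.\ \cite{Tsutsumi}. Let $q_0\in L^2$, $V\in L^\infty$, and $F\in L^1_tL^2_x$. Then \eqref{GP} and \eqref{NLSF} have unique solutions in $C_tL^2_x\cap L^4_tL^\infty_x$ on every bounded time interval. In this norm, the solutions are bounded and Lipschitz in $(q_0,F)$ on bounded sets, and continuous under bounded a.e.\ convergence of $V$.

We call a solution \emph{smooth} if it lies in $C^\infty([0,T];\mathcal S(\R))$. This is the case if $q_0$ is Schwartz and $V$, or $F$, is smooth and compactly supported in $x$. Such solutions depend smoothly on parameters. By approximation, it suffices to prove our estimates for smooth solutions.

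Fix $0\leq\beta\in C^\infty_c(0,1)$ with $\int\beta=1$ and let $\beta_\varepsilon(t)=\varepsilon^{-1}\beta(t/\varepsilon)$. Given finitely many times $t_l\geq0$ and functions $f_l\in L^2$, the \emph{kicked solution} $q^{\rm kick}$ starts from $q_0$, jumps by $-if_l$ at time $t_l$, and solves (NLS) in between. We have
\begin{equation}\label{kick}
\lim_{\varepsilon\to0}q\Bigl[q_0,\sum_l\beta_\varepsilon(\cdot-t_l)f_l\Bigr](t)=q^{\rm kick}(t)\qtq{in $L^2$, for all} t\notin\{t_l\}.
\end{equation}
Indeed, these forces are bounded in $L^1_tL^2_x$, so the cubic term is $O(\varepsilon^{1/2})$ in $L^1([t_l,t_l+\varepsilon];L^2)$. Between the pulses one uses continuity of the (NLS) flow in $L^2$.

The one deep result that we quote is the following.

\begin{theorem}[{\cite[Theorem 1.1]{HKV}}]\label{T:HKV}
For $s>-\frac12$ and $\nu=\pm1$, the \textup{(NLS)} flow on Schwartz space has a jointly continuous extension $\R\times H^s(\R)\to H^s(\R)$.
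\end{theorem}

\begin{definition}
A bounded set $Q\subset H^s(\R)$ is \emph{equicontinuous} if $\sup_{f\in Q}\|f\|_{H^s_\kappa}\to0$ as $\kappa\to\infty$.
\end{definition}

As $s<0$, this says that the high-frequency tails of the $H^s$ norm are uniformly small. Convergent sequences are equicontinuous.

\subsection{The Weyl function}
We call $z\in\C$ \emph{admissible} if $\kappa:=|z|\geq1$ and $\Re z\geq\kappa/3$. In this case $|i\xi\pm z|\simeq\kappa+|\xi|$, so $(\partial\pm z)^{-1}:H^s_\kappa\to H^{s+1}_\kappa$ with uniformly bounded norm. Since $s+1>\frac12$, rescaling the usual embedding and product estimates gives
\begin{equation}\label{product}
\|f\|_{L^\infty}\lesssim\kappa^{-\sigma}\|f\|_{H^{s+1}_\kappa},\qquad
\|fu\|_{H^\tau_\kappa}\lesssim\kappa^{-\sigma}\|f\|_{H^{s+1}_\kappa}\|u\|_{H^\tau_\kappa}\quad(|\tau|\leq s+1).
\end{equation}
We write $\delta_f$ for the derivative of a function of $q$ in the direction $f$.

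\begin{lemma}\label{L:m}
There is a small $\eta>0$ with the following property. Suppose $z$ is admissible, $q\in\mathcal S(\R)$, and $d:=\kappa^{-\sigma}\|q\|_{H^s_\kappa}\leq\eta$. Then the equations
\begin{equation}\label{Riccati}
m_x=zm+q-rm^2,\qquad g_x=-(z-2rm)g+r
\end{equation}
have Schwartz solutions satisfying $\|m\|_{H^{s+1}_\kappa}+\|g\|_{H^{s+1}_\kappa}\lesssim\|q\|_{H^s_\kappa}$, and $q\mapsto m$ is real analytic and Lipschitz in these norms. With $\theta(x):=-\int_x^\infty rm\,dy$, we have
\begin{gather}
\|m\|_{L^\infty}+\|g\|_{L^\infty}+\kappa^{\frac12}\bigl(\|m\|_{L^2}+\|g\|_{L^2}\bigr)\lesssim d,\qquad \|\theta\|_{L^\infty}\lesssim d^2,\label{m bounds}\\
\|m-(\partial-z)^{-1}q\|_{L^2}\lesssim\kappa^{-\frac12}d^3.\label{m linear}
\end{gather}
Moreover, for $f\in\mathcal S(\R)$,
\begin{align}
\delta_fm(x)&=-\int_x^\infty e^{z(x-y)+2\theta(y)-2\theta(x)}\,(f-m^2f^*)(y)\,dy,\label{dm}\\
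\delta_f\theta(x)&=g(x)\,\delta_fm(x)-\int_x^\infty\bigl[m(1+gm)f^*-gf\bigr]\,dy.\label{dtheta}
\end{align}
In particular, $\|\delta_fm\|_{L^2}\lesssim\kappa^{-1}\|f\|_{L^2}$ and $\|\delta_f\theta\|_{L^\infty}\lesssim\kappa^{-\frac12}d\,\|f\|_{L^2}$.
\end{lemma}

\begin{proof}
By \eqref{product}, the equations $m=(\partial-z)^{-1}(q-rm^2)$ and $g=(\partial+z)^{-1}(r+2rmg)$ can be solved in turn by contraction in $H^{s+1}_\kappa$. This gives the assertions about $m$ and $g$; the equations also show that both functions are Schwartz. Multiplication by the indicator of a half-line is bounded on $H^{-s}_\kappa$ because $|s|<\frac12$. Hence $|\theta|\lesssim\|q\|_{H^s_\kappa}\|m\|_{H^{-s}_\kappa}\lesssim d^2$.

Differentiating \eqref{Riccati} yields
\begin{equation}\label{dm ODE}
(\delta_fm)_x=(z-2rm)\,\delta_fm+f-m^2f^*,
\end{equation}
whose only bounded solution is \eqref{dm}. It follows that $(g\,\delta_fm)_x=r\,\delta_fm+g(f-m^2f^*)$. Comparing this with $(\delta_f\theta)_x=f^*m+r\,\delta_fm$ proves \eqref{dtheta}. The last claims follow from Young's inequality.
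\end{proof}

\subsection{The Lax pair and its conservation laws}
Equation (NLS) is the compatibility condition for the system
\begin{equation}\label{Lax}
\psi_x=U\psi,\qquad \psi_t=B\psi,
\end{equation}
where
$$
U=\begin{pmatrix}\frac z2&q\\ r&-\frac z2\end{pmatrix},\qquad
B=i\begin{pmatrix}\frac{z^2}2-qr&zq+q_x\\ zr-r_x&qr-\frac{z^2}2\end{pmatrix}.
$$

\begin{lemma}\label{L:dyn}
Let $q$ be a smooth solution to \eqref{NLSF} that satisfies the hypotheses of Lemma~\ref{L:m} at each time. Then
\begin{equation}\label{theta t}
\theta_t=j+\delta_{-iF}\theta,\qtq{where} j:=2irm_x+ir^2m^2-i(rm)_x.
\end{equation}
If $F=0$ for $x\geq R$, then in this region $\theta_t=j$ and
\begin{equation}\label{psi}
\psi:=e^{\theta-zx/2-iz^2t/2}\begin{pmatrix}m\\1\end{pmatrix}
\end{equation}
solves \eqref{Lax}. Lastly, if $z=\kappa$ is real, then $\rho:=|m|^2/(1-\nu|m|^2)$ obeys
\begin{equation}\label{rho t}
\rho_t=2\,\partial_x\frac{\Im(\bar qm)}{1-\nu|m|^2}+O\bigl(|m|\,|\delta_{-iF}m|\bigr).
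\end{equation}
\end{lemma}

\begin{proof}
We have $q_t=f-iF$ with $f=iq_{xx}-2iq^2r$. By inspection,
\begin{gather*}
\partial_xB_{12}=f+zB_{12}-2qB_{11},\qquad \partial_xB_{21}=f^*-zB_{21}+2rB_{11},\\
\partial_xB_{11}=qB_{21}-rB_{12}.
\end{gather*}
Together with \eqref{Riccati}, these show that $M:=B_{12}+2B_{11}m-B_{21}m^2$ solves \eqref{dm ODE}, that $j=B_{21}m-B_{11}+\frac{iz^2}2$, and that $j_x=f^*m+rM$. Thus $\delta_fm=M$ and $\delta_f\theta=j$, which proves \eqref{theta t}.

If $F=0$ for $x\geq R$, then $\delta_{-iF}m$ and $\delta_{-iF}\theta$ vanish there by \eqref{dm} and \eqref{dtheta}. So $m_t=M$ and $\theta_t=j$, which is the statement $\psi_t=B\psi$. The equation $\psi_x=U\psi$ follows from \eqref{Riccati}.

For $z=\kappa$, let $\omega:=\Re\theta+\frac12\log(1-\nu|m|^2)$. Then \eqref{Riccati} gives $\omega_x=-\nu\kappa\rho$. As $B_{11}$ is imaginary and $B_{21}-\nu\overline{B_{12}}=2i\kappa r$,
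$$
\delta_f\omega=\Re j-\frac{\nu\Re(\bar mM)}{1-\nu|m|^2}=-\frac{2\kappa\Im(rm)}{1-\nu|m|^2}.
$$
Differentiating in $x$ and adding the contribution of $F$, we obtain \eqref{rho t}.
\end{proof}

\section{A priori bounds, local smoothing, and equicontinuity}\label{S:bounds}

\subsection{Bounds in $H^s$}
We start with the forced equation.

\begin{proposition}\label{P:bounds}
There is $\eta_1>0$ with the following property. If $q$ solves \eqref{NLSF} on $[0,T]$ with $T\leq1$, and $K\geq1$ is such that
$$
D:=\|q(0)\|_{H^s_K}+K^s\|F\|_{L^1_tL^2_x}\leq\eta_1K^\sigma,
$$
then
\begin{equation}\label{basic}
\|q\|_{L^\infty_tH^s_K}\lesssim D\qtq{and}\|q\|_S\lesssim K^{-s}D.
\end{equation}
If $q$ is smooth, then Lemma~\ref{L:m} applies for all admissible $z$ with $\kappa\geq K$, and
\begin{equation}\label{LS m}
\|m_x\|_S\lesssim\kappa^{-\sigma}D\,(1+\|q\|_S)\qtq{for real} z=\kappa\geq K.
\end{equation}
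\end{proposition}

\begin{proof}
We take $z=\kappa\geq K$ throughout. Note that
$$
\int_K^\infty\frac{\kappa^{2s+1}\,d\kappa}{\kappa^2+\xi^2}\simeq(K^2+\xi^2)^s.
$$
As long as $K^{-\sigma}\|q(t)\|_{H^s_K}$ is small, this implies
$$
\int_K^\infty\kappa^{2s+1}\|m(t)\|_{L^2}^2\,d\kappa\simeq\|q(t)\|_{H^s_K}^2,
$$
because the error in \eqref{m linear} contributes only $O(K^{-4\sigma}\|q(t)\|_{H^s_K}^6)$. On the other hand, $\rho\simeq|m|^2$, and \eqref{rho t} gives $|\frac d{dt}\int\rho\,dx|\lesssim\kappa^{-1}\|m\|_{L^2}\|F\|_{L^2}$. Therefore
$$
\|m(t)\|_{L^2}\lesssim\|m(0)\|_{L^2}+\kappa^{-1}\|F\|_{L^1_tL^2_x}.
$$
Squaring and integrating against $\kappa^{2s+1}\,d\kappa$ gives $\|q(t)\|_{H^s_K}\lesssim D$. For $\eta_1$ small, a continuity argument extends this to all of $[0,T]$.

Now write $d=\kappa^{-\sigma}D$, so that the bounds of Lemma~\ref{L:m} hold with this $d$. By \eqref{Riccati},
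\begin{gather*}
\nu\Re(rm_x)=|m_x|^2-\tfrac\kappa2\partial_x|m|^2+\Re(\bar r\bar m^2m_x),\\
|q|\leq2|m_x|+2\kappa|m|.
\end{gather*}
We integrate the imaginary part of \eqref{theta t} against $\phi(x)=\sech(x-y)$. Both $\|\theta\|_{L^\infty}$ and $\|\delta_{-iF}\theta\|_{L^1_tL^\infty_x}\lesssim\kappa^{-\frac12}dK^{-s}D$ are $O(d^2)$, so
$$
\iint\phi|m_x|^2\lesssim d^2+\iint\phi\Bigl[\kappa|m|^2+|q||m|+|q|^2|m|^2+|q||m|^2|m_x|\Bigr].
$$
For any $\varepsilon>0$, the bracket is at most $\varepsilon|m_x|^2+C_\varepsilon(\kappa|m|^2+d^2|q|^2)$. As $\kappa\|m\|_{L^2}^2\lesssim d^2$, we obtain \eqref{LS m}. Finally, with $\kappa=K$,
$$
\|q\|_S\lesssim\|m_x\|_S+K\|m\|_{L^\infty_tL^2_x}\lesssim\eta_1\|q\|_S+K^{-s}D,
$$
which completes the proof of \eqref{basic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bounds}]
Hypothesis \eqref{V} is preserved by time translation and by the reversal $q(t)\mapsto\bar q(-t)$, so we consider $t\geq0$. By \eqref{V},
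\begin{equation}\label{Vq}
\|Vq\|_{L^1_tL^2_x}\lesssim_{L,\mu}T^{\frac12}\|q\|_S.
\end{equation}
We apply Proposition~\ref{P:bounds} with $F=Vq$. As long as $D\leq\eta_1K^\sigma$, we get $D\leq\|q_0\|_{H^s_K}+CT^{\frac12}D$. By continuity in $T$, there is $T_1=T_1(s,L,\mu)$, independent of $K$, so that
\begin{equation}\label{step}
\|q\|_{L^\infty([0,T_1];H^s_K)}+K^s\|Vq\|_{L^1([0,T_1];L^2)}\lesssim\|q_0\|_{H^s_K}
\end{equation}
whenever $\|q_0\|_{H^s_K}\leq\frac14\eta_1K^\sigma$. Iterating, we find that
$$
\|q(t)\|_{H^s_K}\leq Ce^{Ct}\|q_0\|_{H^s_K}\qtq{provided} K^\sigma\geq Ce^{Ct}(1+\|q_0\|_{H^s}).
$$
Sending $K\to\infty$ proves equicontinuity. Choosing the smallest such $K$ and using $\|q\|_{H^s}\leq K^{|s|}\|q\|_{H^s_K}$ proves \eqref{apriori}.
\end{proof}

\subsection{Spacetime bounds}
We say that a solution to \eqref{NLSF} on $[0,T]$ has \emph{size $A$} if
$$
\|q(0)\|_{H^s}+\|F\|_{L^1_tL^2_x}\leq A.
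$$
From now on we fix $K=K(A)\geq6$ with $A\leq\eta_1K^\sigma$, and we assume $T\leq1/K$. Implicit constants may depend on $A$, but not on $T$. Thus \eqref{m bounds} holds with $d\lesssim\kappa^{-\sigma}$ for all admissible $z$ with $\kappa\geq K$.

Let $1=\sum_NP_N$ be a smooth Littlewood--Paley decomposition indexed by $N\in\{2^n/T:n\geq0\}$, in which the first piece contains all frequencies $|\xi|\leq1/T$.

\begin{lemma}\label{L:LS}
Solutions of size $A$ satisfy
\begin{equation}\label{LP}
\|P_Nq\|_{L^\infty_tL^2_x}\lesssim N^{-s},\qquad\|P_Nq\|_S\lesssim N^{-\sigma},\qquad\|q\|_S\lesssim T^\sigma.
\end{equation}
For each $\kappa\geq1$, there is a decomposition $q=q^\flat+q^\sharp$ with
\begin{equation}\label{split}
\begin{gathered}
\|q^\sharp\|_S+\kappa^{-1}\bigl(\|q^\flat\|_S+\|q^\flat_x\|_S\bigr)\lesssim\min\{T^\sigma,\kappa^{-\sigma}\},\\
\|q^\flat\|_{L^\infty_{t,x}}\lesssim\kappa^{1-\sigma}.
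\end{gathered}
\end{equation}
If $q$ is smooth, then $\|m_x\|_S\lesssim\kappa^{-\sigma}$ for all admissible $z$ with $\kappa\geq K$.
\end{lemma}

\begin{proof}
The first bound in \eqref{LP} follows from \eqref{basic}, and it implies the second when $N=1/T$. For larger $N$, take $z=N$ and write $q=m_x-Nm+rm^2$. Since $N\|P_Nm\|_S\lesssim\|m_x\|_S$, the second bound follows from \eqref{basic} and \eqref{LS m}. Summation gives the third.

For \eqref{split}, set $q^\flat=\sum_{N\leq\kappa}P_Nq$, which is zero if $\kappa<1/T$, and use \eqref{LP} with Bernstein's inequality. Finally,
$$
m_x=\partial(\partial-z)^{-1}(q^\sharp-rm^2)+(\partial-z)^{-1}q^\flat_x,
$$
and the two operators are convolutions with measures of total variation $O(1)$ and $O(\kappa^{-1})$, respectively.
\end{proof}

\begin{lemma}\label{L:Y}
Let $s>-\frac14$. There are $T_0=T_0(A)\leq1/K$ and $p_0>3$ so that for $T\leq T_0$, solutions of size $A$ satisfy
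$$
\|q\|_Y\lesssim T^\gamma\qtq{and}\sup_y\|q\|_{L^{p_0}([0,T]\times[y,y+1])}\lesssim1.
$$
\end{lemma}

\begin{proof}
Fix $4<p_1<1/|s|$ and define $p\in(1,2)$ by $\frac1p=\frac12+\frac2{p_1}$. Interpolating in \eqref{LP} gives
\begin{equation}\label{p1}
\sup_y\|q\|_{L^{p_1}_tL^2_x([y,y+1])}\lesssim\sum_NN^{-s-\frac1{p_1}}\lesssim T^{s+\frac1{p_1}}.
\end{equation}
Let $\phi$ be any translate of a fixed bump function and put $v=\phi q$. Then
$$
iv_t+v_{xx}=H+\phi F+2\nu|q|^2v,\qtq{where}H=2(\phi'q)_x-\phi''q.
$$
By \eqref{split} with $\kappa=N$, or by \eqref{LP} if $N=1/T$,
$$
\|P_Nv\|_{L^2_{t,x}}+N^{-1}\|P_NH\|_{L^2_{t,x}}\lesssim N^{-\sigma}.
$$

Divide $[0,T]$ into intervals $J$ of length $1/N$. In each, pick $t_J$ with $\|P_Nv(t_J)\|_{L^2}\leq N^{\frac12}\|P_Nv\|_{L^2_JL^2_x}$ and write the Duhamel formula from this time. We estimate the cubic term by the dispersive bound and Young's inequality in time. For the other terms we use H\"older's inequality and the $L^4_tL^\infty_x$ Strichartz estimate. This gives
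\begin{align*}
\|P_Nv\|_{L^2_JL^\infty_x}\lesssim{}& N^{\frac14}\|P_Nv\|_{L^2_JL^2_x}+N^{-\frac34}\|P_NH\|_{L^2_JL^2_x}\\
&+N^{-\frac14}\|F\|_{L^1_JL^2_x}+N^{\frac1p-1}\bigl\||q|^2v\bigr\|_{L^p_JL^1_x}.
\end{align*}
We take the $\ell^2$ norm in $J$ and then sum in $N$. Using \eqref{p1} and $\sigma-\frac14=\gamma>0$,
$$
\|v\|_{L^2_tL^\infty_x}\lesssim T^\gamma+T^{\frac14}+T^{1-\frac1p}\,T^{2s+\frac2{p_1}}\|v\|_{L^2_tL^\infty_x}\lesssim T^\gamma+T^{2\gamma}\|v\|_{L^2_tL^\infty_x}.
$$
This proves the first claim for $T_0$ small. The second follows by interpolation with \eqref{p1}, with $p_0=4-\frac4{p_1}$.
\end{proof}

\subsection{From local to global convergence}

\begin{proposition}\label{P:upgrade}
Let $q_n$ be solutions of size $A$ with forces $F_n$. Suppose that $q_n(0)$ converges in $H^s$, that
$$
\lim_{\ell\to\infty}\sup_n\|F_n\|_{L^1_tL^2_x(|x|\geq\ell)}=0,
$$
and that $\phi q_n$ is Cauchy in $C_tH^{-1}$ for every $\phi\in C^\infty_c(\R)$. Then $q_n$ is Cauchy in $C_tH^s\cap S$.
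\end{proposition}

\begin{proof}
We may assume that each $q_n$ is smooth. Let $m_n$ be its Weyl function at $z=K$. Let $\phi_\ell(x)=\phi_1(x/\ell)$, where $\phi_1$ is smooth, vanishes for $x\leq1$, and equals one for $x\geq2$. Integrating \eqref{rho t} against $\phi_\ell^2$ and using \eqref{dm}, we find
$$
\|\phi_\ell m_n(t)\|_{L^2}^2\lesssim\|\phi_\ell m_n(0)\|_{L^2}^2+\ell^{-\frac12}\|q_n\|_S\|m_n\|_{L^\infty_tL^2_x}+\|F_n\|_{L^1_tL^2_x(x\geq\ell)}.
$$
As $m_n(0)$ converges in $L^2$, this tends to zero as $\ell\to\infty$, uniformly in $n$ and $t$. By interpolation with the bound in $H^{s+1}$, so does $\|\phi_\ell m_n\|_{H^{-s}}$. Now
$$
\phi_\ell q_n=(\partial-K)(\phi_\ell m_n)-\phi_\ell'm_n+(r_nm_n)(\phi_\ell m_n).
$$
Here $r_nm_n$ is bounded in $H^s$, and $H^s\cdot H^{-s}\subset H^{-1}$ by duality. Thus $\phi_\ell q_n\to0$ in $C_tH^{-1}$, uniformly in $n$. The left half-line is handled by reflection. It follows that $q_n$ is Cauchy in $C_tH^{-1}$.

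Proposition~\ref{P:bounds}, applied with arbitrarily large $K$, shows that the functions $q_n(t)$ form an equicontinuous set. Since $\|f\|_{H^s}\lesssim\kappa\|f\|_{H^{-1}}+\|f\|_{H^s_\kappa}$ for all $\kappa\geq1$, the sequence is Cauchy in $C_tH^s$. Lastly, \eqref{LP} gives
\[
\|q_n-q_{n'}\|_S\lesssim\sum_N\min\bigl\{N^{-\sigma},N^{-s}\|q_n-q_{n'}\|_{C_tH^s}\bigr\}\to0.\qedhere
\]
\end{proof}

\section{Dependence on a localized force}\label{S:force}

Until the last subsection, we assume that $-\frac14<s<0$, $T\leq T_0(A)$, and $R\geq1$. We consider a smooth family $q^\lambda$, $0\leq\lambda\leq1$, of smooth solutions of size $A$ such that
\begin{equation}\label{family}
\text{$q^\lambda(0)$ is independent of $\lambda$}\qtq{and}\text{$F^\lambda=0$ for $|x|\geq R$.}
\end{equation}
A dot denotes $\partial_\lambda$. We fix $\lambda$, drop it from the notation, and set
$$
w:=\dot q,\qquad W(t):=\sup_{k\geq0}\,e^{-k}\|w\|_{L^\infty([0,t];L^2(|x|\leq R+k))},\qquad W:=W(T),
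$$
where $k$ ranges over the integers. Implicit constants will not depend on $R$.

\subsection{The Lax pair in the exterior}
In this subsection and the next, we translate space so that the region $x\geq R$ becomes $x\geq0$. Fix a real $\chi\in C^\infty_c(0,1)$ with $\int\chi^2=1$, and let $\chi_k(x)=\chi(x-k)$ and $I_k=[k,k+1]$. We write
$$
[u]_p:=\sup_{k\geq0}\,e^{-k}\|u\|_{L^\infty_tL^p_x(I_k)},
$$
so that $[w]_2\lesssim W$. We write $[u]_p'$ when the supremum is restricted to $k\geq2$. Let
$$
\Omega:=\bigl\{z\in\C:|\Re z|<K+\tfrac12|\Im z|\bigr\},\qquad\Gamma:=\partial\Omega\cap\{\Re z>0\}.
$$
Each $z\in\Gamma$ is admissible and has $\Re z\geq K\geq6$. As always, $\kappa=|z|$.

\begin{lemma}\label{L:theta}
Let $z\in\Gamma$ and put $\vartheta:=\dot\theta-g\dot m$. Then
\begin{gather}
\kappa[\dot m]_2+\kappa^{\frac12}[\dot m]_\infty\lesssim W,\label{mdot}\\
[\dot\theta]_\infty+[\vartheta]_\infty+[\vartheta_x]_2\lesssim\kappa^{-\sigma}W.\label{thetadot}
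\end{gather}
\end{lemma}

\begin{proof}
By \eqref{dm}, $|\dot m(x)|\lesssim\int_x^\infty e^{-(y-x)\Re z}|w(y)|\,dy$. Young's inequality then gives \eqref{mdot}, and so $[g\dot m]_\infty\lesssim\kappa^{-\sigma-\frac12}W$. By \eqref{dtheta}, $|\vartheta_x|\lesssim\kappa^{-\sigma}|w|$. This bounds $[\vartheta_x]_2$, and hence the oscillation of $\vartheta$ on each $I_k$. It remains to bound an average. With $\zeta=\chi_k^2$, we claim that
\begin{equation}\label{average}
\Bigl|\int\zeta\,\dot\theta(t)\,dx\Bigr|\lesssim\kappa^{-\sigma}e^kW.
\end{equation}

By \eqref{family} and Lemma~\ref{L:dyn}, we have $\dot\theta(0)=0$, and $\theta_t=j$ on $I_k$ for every $\lambda$. Therefore
$$
\int\zeta\,\dot\theta(t)\,dx=i\int_0^t\!\!\int2\zeta w^*m_x+2\zeta r\dot m_x+(2\zeta rm+\zeta')(w^*m+r\dot m)\,dx\,dt'.
$$
In $L^2([0,T]\times I_k)$, we have
$$
\|w\|+\kappa\|\dot m\|+\|\dot m_x\|+\kappa^\sigma\|w^*m+r\dot m\|\lesssim e^kW,
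$$
by \eqref{mdot}, \eqref{dm ODE}, and $\|q\|_S\lesssim1$. This controls the third term. It also controls the first, because $\|m_x\|_S\lesssim\kappa^{-\sigma}$. In the second we write $r=r^\flat+r^\sharp$ as in \eqref{split} and integrate by parts in the low-frequency piece:
$$
\Bigl|\iint\zeta r\dot m_x\Bigr|\lesssim\|r^\sharp\|\,\|\dot m_x\|+\|(\zeta r^\flat)_x\|\,\|\dot m\|\lesssim\kappa^{-\sigma}e^kW.
$$
This proves \eqref{average}.
\end{proof}

On $[0,T]\times[0,\infty)$, each $q^\lambda$ solves (NLS). So for \emph{every} $z\in\C$, the system \eqref{Lax} has a matrix solution $\Psi$ in this region with $\Psi(0,0)=I$. As $\det\Psi=1$, we may write
$$
X:=\dot\Psi\Psi^{-1}=\begin{pmatrix}a&b\\c&-a\end{pmatrix}.
$$
This matrix is entire in $z$. By Gronwall's inequality, it is $O(e^{C|z|^2})$ locally uniformly in $(t,x)$. The constants here depend on high norms of the solution, and we will use this bound only qualitatively. We have
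\begin{equation}\label{X}
X_x=[U,X]+\dot U,\qquad X_t=[B,X]+\dot B,\qquad X|_{t=0}=0.
\end{equation}
With $\Sigma=\bigl(\begin{smallmatrix}0&1\\ \nu&0\end{smallmatrix}\bigr)$, one has $U(-\bar z)=\Sigma\,\overline{U(z)}\,\Sigma^{-1}$, and likewise for $B$. The same therefore holds for $\Psi$ and $X$, which gives
\begin{equation}\label{sym}
a(-\bar z)=-\overline{a(z)},\qquad b(-\bar z)=\nu\,\overline{c(z)}.
\end{equation}

The next lemma shows that $X$ does not grow on the lower half of $\partial\Omega$. This half corresponds to negative frequencies, that is, to waves traveling toward the support of the force.

\begin{lemma}\label{L:X}
Let $z\in\partial\Omega$ and $\Lambda(z):=\exp\bigl(2T|\Re z|\max\{\Im z,0\}\bigr)$. Then $[b]_2'\lesssim\Lambda\kappa^{-1}W$, and $a=a_0+a_1$ with
$$
[a_0]'_\infty+[\partial_xa_0]'_2\lesssim\kappa^{-\sigma}W,\qquad[a_1]'_\infty\lesssim\Lambda\kappa^{-\sigma-\frac12}W.
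$$
\end{lemma}

\begin{proof}
Let $z\in\Gamma$. The solution \eqref{psi} satisfies $\psi=\Psi\,\psi(0,0)$, and $\psi(0,0)$ is independent of $\lambda$. Hence $\dot\psi=X\psi$, which reads
\begin{equation}\label{ab}
a=cm-\dot\theta,\qquad b=\dot m+2m\dot\theta-cm^2.
\end{equation}
We will show that
\begin{equation}\label{c}
\kappa[c]_2'+\kappa^{\frac12}[c]_\infty'\lesssim\Lambda W.
\end{equation}
This suffices. On $\Gamma$, the claims follow from \eqref{ab}, \eqref{c}, \eqref{m bounds}, and Lemma~\ref{L:theta}, with $a_0=-\vartheta$ and $a_1=cm-g\dot m$. Here we use $2\sigma>\frac12$ to get $[m\dot\theta]_2\lesssim\kappa^{-\frac12-2\sigma}W\leq\kappa^{-1}W$. On the other component of $\partial\Omega$, the claims then follow from \eqref{sym} and \eqref{c}.

We first bound an average of $c$ over $I_0$, using the time equation. By \eqref{X}, \eqref{ab}, and the identity $\theta_t=B_{21}m-B_{11}+\frac{iz^2}2$,
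$$
c_t=2B_{21}a-2B_{11}c+\dot B_{21}=(2\theta_t-iz^2)c+e^{2\theta}\partial_\lambda\bigl(e^{-2\theta}B_{21}\bigr).
$$
Let $\zeta=\chi^2$ and $c_0(t):=\int\zeta e^{z(y-1)-2\theta}c\,dy$. Then $c_0(0)=0$, and integration by parts gives
$$
c_0'+iz^2c_0=i\,\partial_\lambda\int e^{z(y-1)-2\theta}\bigl[(2z\zeta+\zeta')r-2\zeta r^2m\bigr]\,dy.
$$
On $[0,T]\times I_0$ we have $|\dot\theta|+|\dot m|\lesssim W$, $\|w\|_{L^2}\lesssim W$, and $\|q\|_{L^2}\lesssim1$. So the right-hand side is $O(\kappa W)$ in $L^1([0,T])$. As $|e^{-iz^2t}|\leq\Lambda$ for $0\leq t\leq T$, we deduce that
\begin{equation}\label{c0}
|c_0(t)|\lesssim\Lambda\kappa W.
\end{equation}

We now use the space equation. By \eqref{X} and \eqref{ab},
$$
c_x=-(z-2rm)c-2r\dot\theta+w^*.
$$
Set $\tilde c:=c+2g\dot\theta-g^2\dot m$. Using \eqref{Riccati}, \eqref{dm ODE}, and $\dot\theta_x=w^*m+r\dot m$, we compute
$$
\partial_x\bigl(e^{zx-2\theta}\tilde c\bigr)=e^{zx-2\theta}\bigl[(1+gm)^2w^*-g^2w\bigr].
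$$
By Lemma~\ref{L:theta} and $2\sigma>\frac12$,
\begin{equation}\label{c diff}
\kappa[\tilde c-c]_2+\kappa^{\frac12}[\tilde c-c]_\infty\lesssim W.
\end{equation}
Integrate the equation for $\tilde c$ from $y\in I_0$ to $x\geq2$ and average against $\zeta(y)$. In view of \eqref{c0} and \eqref{c diff}, this yields
$$
|\tilde c(t,x)|\lesssim\Lambda\kappa We^{-(x-1)\Re z}+\int_0^xe^{-(x-y)\Re z}|w(t,y)|\,dy.
$$
As $\Re z\geq\kappa/3$, the first term is $O(\Lambda\kappa^{-1}W)$. Young's inequality and \eqref{c diff} now give \eqref{c}.
\end{proof}

\subsection{The incoming waves}

\begin{proposition}\label{P:incoming}
For all $k\geq2$,
$$
\int_0^T\!\!\int_{-\infty}^0|\xi|\,\bigl|\widehat{\chi_kw}(t,\xi)\bigr|^2\,d\xi\,dt\lesssim T^{2\gamma}e^{2k}W^2.
$$
\end{proposition}

\begin{proof}
The frequencies $-1\leq\xi\leq0$ contribute $O(Te^{2k}W^2)$, so we consider $\xi\leq-1$. By \eqref{X}, $b_x=zb-2qa+w$. Hence
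$$
(\partial-z)(\chi_kb)=\chi_kw-G,\qtq{where}G(t,x,z):=2\chi_kqa-\chi_k'b.
$$
This holds for all $z\in\C$. Taking the Fourier transform and choosing $z=i\xi$ gives
\begin{equation}\label{identity}
\widehat{\chi_kw}(t,\xi)=\widehat G(t,\xi,i\xi).
\end{equation}
We will estimate $G$ on $\partial\Omega$ and then recover \eqref{identity} by Cauchy's formula.

Let $z\in\partial\Omega$. Using \eqref{split} and Lemma~\ref{L:X}, we write $G=G_1+G_2$ with
$$
G_1=2\chi_kq^\sharp a_0+2\chi_kqa_1-\chi_k'b,\qquad G_2=2\chi_kq^\flat a_0.
$$
Note that $\min\{T^\sigma,\kappa^{-\sigma}\}\leq T^\gamma\kappa^{-\frac14}$. Therefore
\begin{align*}
\|G_1\|_{L^2_{t,x}}&\lesssim\bigl(T^\gamma\kappa^{-\frac14-\sigma}+T^\sigma\kappa^{-\frac12-\sigma}+T^{\frac12}\kappa^{-1}\bigr)\Lambda e^kW,\\
\kappa^{-1}\|\partial_xG_2\|_{L^2_{t,x}}&\lesssim\bigl(T^\gamma\kappa^{-\frac14-\sigma}+T^{\frac12}\kappa^{-2\sigma}\bigr)e^kW.
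\end{align*}
For the very last term, in which the derivative falls on $a_0$, we used the $L^\infty$ bound on $q^\flat$. As $\sigma=\frac14+\gamma$, it follows that
\begin{equation}\label{G}
\Bigl\|\frac{|\xi|}{\kappa+|\xi|}\,\widehat G(t,\xi,z)\Bigr\|_{L^2_{t,\xi}}\lesssim T^\gamma\kappa^{-\frac12-\gamma}\Lambda(z)\,e^kW.
\end{equation}

To remove the factor $\Lambda$, we use the entire function
$$
h(z):=\frac1{\sqrt\pi}\int_0^\infty e^{(z+iy)^2}\,dy.
$$
It satisfies $h(z)+h(-z)=1$, as well as $|h(z)|\leq e^{\Re(z^2)}$ for $\Im z\geq0$. Since $T\leq\frac16$, these imply that $|h|\Lambda\lesssim1$ on $\partial\Omega$. Moreover, $h(i\xi)\geq\frac12$ for $\xi\leq0$.

Fix $t$ and $\xi\leq-1$. The function $z\mapsto h(z)\widehat G(t,\xi,z)$ is entire of order at most two. By Lemma~\ref{L:X}, it is bounded on $\partial\Omega$. Up to a bounded set, $\Omega$ is the union of two sectors of opening $2\arctan\frac12<\frac\pi2$. So the function is bounded in $\Omega$, by the Phragm\'en--Lindel\"of principle. We also have $\Re(z^2)\leq C-\frac12|z|^2$ on $\overline\Omega$. This justifies the Cauchy formula
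$$
h(i\xi)\,\widehat G(t,\xi,i\xi)=\frac1{2\pi i}\int_{\partial\Omega}\frac{z\,e^{1+z^2/\xi^2}}{i\xi\,(z-i\xi)}\,h(z)\,\widehat G(t,\xi,z)\,dz.
$$
For $z\in\partial\Omega$ and $|\xi|\geq1$, the kernel obeys
$$
|\xi|^{\frac12}\biggl|\frac{z\,e^{1+z^2/\xi^2}}{\xi\,(z-i\xi)}\biggr|\lesssim\frac{\kappa^{-\frac12}|\xi|}{\kappa+|\xi|}\Bigl(\frac\kappa{|\xi|}\Bigr)^{\frac32}e^{-\frac{\kappa^2}{2\xi^2}}\lesssim\frac{\kappa^{-\frac12}|\xi|}{\kappa+|\xi|}.
$$
By \eqref{identity}, \eqref{G}, and Minkowski's inequality, we conclude that
\[
\bigl\||\xi|^{\frac12}\widehat{\chi_kw}\bigr\|_{L^2([0,T]\times(-\infty,-1])}\lesssim T^\gamma e^kW\int_{\partial\Omega}|z|^{-1-\gamma}\,|dz|\lesssim T^\gamma e^kW.\qedhere
\]
\end{proof}

\subsection{The local mass estimate}
We return to the original coordinates. By reflection, Proposition~\ref{P:incoming} also bounds the positive frequencies of $w$ to the left of $-R$.

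\begin{proposition}\label{P:lin}
In addition to \eqref{family}, suppose that
$$
\dot F=Vw+f+i\partial_tZ,
$$
where $|V|\leq L$, and $Z$ is smooth and vanishes both for $|x|\geq R$ and for $t=0$. After decreasing $T_0(A)$ if necessary, we have
$$
\|w\|_{L^\infty_tL^2_x(-R,R)}\leq Ce^{C(RT^{2\gamma}+LT)}\bigl(\|f\|_{L^1_tL^2_x}+\|Z\|_{L^\infty_tH^2_x}\bigr),
$$
where $C$ depends only on $s$ and $A$.
\end{proposition}

\begin{proof}
Let $\mathcal E=\|f\|_{L^1_tL^2_x}+\|Z\|_{L^\infty_tH^2_x}$ and $E(t)=W(t)+\mathcal E$. The function $v=w-Z$ vanishes at $t=0$ and solves
$$
iv_t+v_{xx}=H:=4qrw+2q^2w^*+Vw+f-Z_{xx}.
$$
For $k\geq2$, let $\phi_k(x)=\int_{|x|-R-k}^\infty\chi^2\,dy$ and $\chi_k^\pm(x)=\chi(\pm x-R-k)$. As $v=w$ on the support of $\phi_k'$,
$$
\frac d{dt}\int\phi_k|v|^2\,dx=-2\int\xi\,\bigl|\widehat{\chi_k^+w}\bigr|^2\,d\xi+2\int\xi\,\bigl|\widehat{\chi_k^-w}\bigr|^2\,d\xi+2\Im\int\phi_k\bar vH\,dx.
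$$
We integrate over $[0,t]$. In the first two terms, the outgoing frequencies have a favorable sign. The incoming ones contribute $O(T^{2\gamma}e^{2k}E(t)^2)$, by Proposition~\ref{P:incoming} on the interval $[0,t]$. By Lemma~\ref{L:Y}, the part of $\iint\phi_k|q|^2|w||v|$ coming from $|x|\geq R$ is bounded by a multiple of
$$
\sum_{l=0}^k\|q\|_Y^2\,e^{2l}E(t)^2\lesssim T^{2\gamma}e^{2k}E(t)^2.
$$
We estimate the remaining terms by Cauchy--Schwarz, divide by $e^{2k}$, and take the supremum over $k$ and over earlier times. The indices $k=0,1$ in the definition of $W$ are controlled by $k=2$. The result is
$$
E(t)^2\lesssim T^{2\gamma}E(t)^2+\mathcal E\,E(t)+\int_0^t\bigl(\|q(t')\|_{L^\infty(-R,R)}^2+L\bigr)E(t')^2\,dt'.
$$
For $T_0$ small, the first term can be absorbed. By Lemma~\ref{L:Y}, we have $\int_0^T\|q\|^2_{L^\infty(-R,R)}\,dt\lesssim RT^{2\gamma}$. Gronwall's inequality completes the proof.
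\end{proof}

\subsection{The Lipschitz bound and its threshold}

\begin{proof}[Proof of Theorem~\ref{T:force}]
Let $s>-\frac14$. We may assume that $q_0$ is Schwartz and that $F_0,F_1$ are smooth. Apply Proposition~\ref{P:lin} to $q^\lambda=q[q_0,(1-\lambda)F_0+\lambda F_1]$, with $V=Z=0$ and $f=F_1-F_0$. Integrating in $\lambda$ gives \eqref{Lip}, with one constant for all $T\leq T_0(A)$.

Now let $s<-\frac14$ and suppose that \eqref{Lip} holds for some $A,T,R,C$. We take $F_0=0$ and let $F_1$ approach a kick at time zero, as in \eqref{kick}. Differentiating in the amplitude of the kick gives
\begin{equation}\label{contra}
\|w(t)\|_{L^2(-R,R)}\leq C\|w(0)\|_{L^2}\qtq{for}0\leq t\leq T.
\end{equation}
This holds whenever $w(0)\in C^\infty_c(-R,R)$ and $w$ solves the linearization of (NLS) about a smooth solution $q$ with $\|q(0)\|_{H^s}<A$.

Let $u$ be any smooth solution to (NLS), and let $v$ solve the linearization about $u$ with $v(0)\in C^\infty_c(\R)$. Choose $\frac1{2|s|}<\alpha<2$ and set $N=\lambda^\alpha$, where now $\lambda\to\infty$. We define $q$ and $w$ by applying the symmetry
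$$
u\longmapsto\lambda e^{iNx-iN^2t}\,u\bigl(\lambda^2t,\lambda(x-2Nt)\bigr)
$$
to $u$ and $v$, respectively. Since $\alpha>1$, we have $\|q(0)\|_{H^s}^2\lesssim\lambda N^{2s}\to0$. At time $t=\tau/\lambda^2$, the displacement $2Nt$ tends to zero. So \eqref{contra} yields $\|v(\tau)\|_{L^2}\leq C\|v(0)\|_{L^2}$ for all $\tau\geq0$. Integrating along segments, we see that at every positive time the (NLS) flow is $C$-Lipschitz in $L^2$ on $C^\infty_c$ data.

This contradicts the small-dispersion analysis of \cite{CCTill}, as follows. If $u(0)=\lambda\varphi$ with $\varphi\in C^\infty_c$, then $\lambda^{-1}u(\lambda^{-2}\tau)$ solves (NLS) with $\partial_x^2$ replaced by $\lambda^{-2}\partial_x^2$. By an $H^1$ energy estimate, it converges to $\varphi e^{-2i\nu\tau|\varphi|^2}$ as $\lambda\to\infty$. The map $\varphi\mapsto\varphi e^{-2i\nu\tau|\varphi|^2}$ would thus be $C$-Lipschitz in $L^2$ for every $\tau$. But its derivative in the direction $\varphi$ grows linearly with $\tau$.
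\end{proof}

\section{Global well-posedness in negative Sobolev spaces}\label{S:gwp}

In this section $-\frac14<s<0$. We first treat the forced equation.

\begin{proposition}\label{P:forced}
Fix $A>0$, $R\geq1$, and $T\leq T_0(A)$. The map $(q_0,F)\mapsto q[q_0,F]$ extends continuously to
$$
\bigl\{(q_0,F)\in H^s\times L^1_tL^2_x(-R,R):\|q_0\|_{H^s}+\|F\|_{L^1_tL^2_x}<A\bigr\},
$$
with values in $C_tH^s\cap S$. The extension satisfies \eqref{Lip} and $\|q\|_S\lesssim1$.
\end{proposition}

\begin{proof}
Let $(q_{0,n},F_n)$ converge to a point of this set, with $q_{0,n}\in L^2$. We must show that the solutions are Cauchy in $C_tH^s\cap S$; the two estimates then pass to the limit. We may assume that each $q_{0,n}$ is Schwartz. By Proposition~\ref{P:upgrade}, it suffices to show that $\phi\,q[q_{0,n},F_n]$ is Cauchy in $C_tH^s$ for each $\phi\in C^\infty_c$. Enlarging $R$, we may assume that $\phi$ is supported in $(-R,R)$. By \eqref{Lip}, we may also replace $F_n$, for large $n$, by a single $F\in C^\infty_c((0,T)\times(-R,R))$, at the cost of an arbitrarily small error.

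Divide $[0,T]$ into intervals $[t_l,t_{l+1}]$ of equal length $\tau$. For $\varepsilon<\tau$, let
$$
F^\varepsilon(t):=\sum_l\beta_\varepsilon(t-t_l)f_l,\qtq{where}f_l:=\int_{t_l}^{t_{l+1}}F(t)\,dt.
$$
Then $\|F^\varepsilon\|_{L^1_tL^2_x}\leq\|F\|_{L^1_tL^2_x}$. Moreover, $F^\varepsilon-F=i\partial_tZ$, where $Z$ vanishes at every $t_l$ and so $\|Z\|_{L^\infty_tH^2_x}\leq2\tau\|F\|_{L^\infty_tH^2_x}$. Applying Proposition~\ref{P:lin} along the segment from $F$ to $F^\varepsilon$, we get
$$
\bigl\|q[q_{0,n},F^\varepsilon]-q[q_{0,n},F]\bigr\|_{L^\infty_tL^2_x(-R,R)}\lesssim_{R,F}\tau,
$$
uniformly in $n$ and $\varepsilon$. By \eqref{kick}, the same bound holds with $q[q_{0,n},F^\varepsilon]$ replaced by the kicked solution $q_n^{\rm kick}$.

For fixed $\tau$, finitely many applications of Theorem~\ref{T:HKV} show that $q_n^{\rm kick}$ is Cauchy in $L^\infty_tH^s$. Consequently,
$$
\limsup_{n,n'\to\infty}\bigl\|\phi\,q[q_{0,n},F]-\phi\,q[q_{0,n'},F]\bigr\|_{C_tH^s}\lesssim_{R,F,\phi}\tau.
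$$
As $\tau$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $q_{0,n}\in L^2$ be Cauchy in $H^s$, with norms less than $A_0$, and let $q_n$ be the corresponding solutions to \eqref{GP}. We will show that
\begin{equation}\label{goal}
q_n\text{ is Cauchy in }C([0,T];H^s)\cap S
\end{equation}
for some $T>0$ that depends on the data only through $A_0$ and is unaffected by translating $V$ in time. By \eqref{apriori}, this statement can be iterated to reach any positive time. Negative times follow by reversal.

\emph{Step 1: Compactly supported potentials.} Suppose that $V=0$ for $|x|\geq R$. Let $A=A_0+2$ and let $\mathcal B$ be the closed unit ball of $L^1_tL^2_x(-R,R)$. For $\|q_0\|_{H^s}\leq A_0$ and $F\in\mathcal B$, we use Proposition~\ref{P:forced} to define
$$
\mathcal T(q_0,F):=V\,q[q_0,F].
$$
By \eqref{Vq}, this map is continuous and $\|\mathcal T(q_0,F)\|_{L^1_tL^2_x}\lesssim T^{\frac12}$. By \eqref{Lip},
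$$
\|\mathcal T(q_0,F_1)-\mathcal T(q_0,F_0)\|_{L^1_tL^2_x}\lesssim_RLT\,\|F_1-F_0\|_{L^1_tL^2_x}.
$$
So for small $T=T(A_0,R,L,\mu)$, the map $\mathcal T(q_0,\cdot)$ is a contraction of $\mathcal B$, uniformly in $q_0$. Its fixed point $F(q_0)$ depends continuously on $q_0\in H^s$, and hence so does $q[q_0,F(q_0)]\in C_tH^s\cap S$. When $q_0\in L^2$, this function is the solution to \eqref{GP}, by uniqueness in the $L^2$ theory. This proves \eqref{goal} for compactly supported $V$. By iteration, it then holds for every $T$.

\emph{Step 2: General potentials.} For integers $R\geq1$, let $V_R=V\,1_{\{|x|\leq R\}}$. Given $q_0\in L^2$ with $\|q_0\|_{H^s}<A_0$, let $q$ and $q^{(R)}$ be the solutions with potentials $V$ and $V_R$, respectively. We claim that for small $T=T(A_0,L,\mu)$,
\begin{equation}\label{telescope}
\|q^{(R+1)}-q^{(R)}\|_{L^\infty_tL^2_x(-R,R)}\lesssim e^{-\mu R/2},
\end{equation}
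uniformly in $R$ and $q_0$.

To prove this, we may take $q_0$ to be Schwartz and replace $V_R,V_{R+1}$ by their mollifications $\widetilde V_R,\widetilde V_{R+1}$ at a scale less than one. Let $q^\lambda$ solve \eqref{GP} with potential $V^\lambda=(1-\lambda)\widetilde V_R+\lambda\widetilde V_{R+1}$. These potentials obey \eqref{V} with $L$ replaced by $Le^\mu$. By \eqref{step}, for small $T$ each $q^\lambda$ is a solution to \eqref{NLSF} of size $A=A(A_0)$. Its force $F^\lambda=V^\lambda q^\lambda$ vanishes for $|x|\geq R+2$, and
$$
\dot F=V^\lambda w+f,\qtq{where}f=(\widetilde V_{R+1}-\widetilde V_R)\,q^\lambda.
$$
Since $f$ is supported in $R-1\leq|x|\leq R+2$, we have $\|f\|_{L^1_tL^2_x}\lesssim e^{-\mu R}\|q^\lambda\|_S\lesssim e^{-\mu R}$. Proposition~\ref{P:lin} thus bounds the left-hand side of \eqref{telescope} by a multiple of $e^{CRT^{2\gamma}-\mu R}$. Choosing $T$ so that $CT^{2\gamma}\leq\mu/2$ proves the claim.

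By the $L^2$ theory, $q^{(R)}\to q$ in $C_tL^2_x$ as $R\to\infty$. Summing \eqref{telescope} therefore gives
$$
\sup_n\|q_n-q_n^{(R)}\|_{L^\infty_tL^2_x(-R,R)}\lesssim e^{-\mu R/2}.
$$
By Step~1, $q_n^{(R)}$ is Cauchy in $C_tH^s$ for each $R$. Hence $\phi q_n$ is Cauchy in $C_tH^s$ for each $\phi\in C^\infty_c$. Moreover, $\|Vq_n\|_{L^1_tL^2_x(|x|\geq\ell)}\lesssim e^{-\mu\ell}$. Proposition~\ref{P:upgrade} now yields \eqref{goal}.

\emph{Step 3: Conclusion.} We have shown that the solution map sends $H^s$-Cauchy sequences in $L^2$ to Cauchy sequences in $C([-T,T];H^s)$, for every $T$. As $L^2$ is dense in $H^s$, the map has a unique continuous extension. By \eqref{goal}, the approximating solutions also converge in $L^2_{\mathrm{loc}}(\R^2)$. By Lemma~\ref{L:Y}, they are bounded in $L^{p_0}_{\mathrm{loc}}(\R^2)$ with $p_0>3$. They therefore converge in $L^3_{\mathrm{loc}}(\R^2)$, and the limit satisfies \eqref{GP} in the sense of distributions.
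\end{proof}

\begin{thebibliography}{99}

\bibitem{Bennewitz} C. Bennewitz, \emph{A proof of the local Borg--Marchenko theorem}, Comm. Math. Phys. \textbf{218} (2001).

\bibitem{BGT} N. Burq, P. G\'erard, and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. \textbf{126} (2004).

\bibitem{CCT03} M. Christ, J. Colliander, and T. Tao, \emph{Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations}, Amer. J. Math. \textbf{125} (2003).

\bibitem{CCTill} M. Christ, J. Colliander, and T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{CCT08} M. Christ, J. Colliander, and T. Tao, \emph{A priori bounds and weak solutions for the nonlinear Schr\"odinger equation in Sobolev spaces of negative order}, J. Funct. Anal. \textbf{254} (2008).

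\bibitem{FIS} A. S. Fokas, A. R. Its, and L.-Y. Sung, \emph{The nonlinear Schr\"odinger equation on the half-line}, Nonlinearity \textbf{18} (2005).

\bibitem{GPR} P. Germain, F. Pusateri, and F. Rousset, \emph{The nonlinear Schr\"odinger equation with a potential in dimension 1}, arXiv:1704.00061.

\bibitem{Grunrock} A. Gr\"unrock, \emph{Bi- and trilinear Schr\"odinger estimates in one space dimension with applications to cubic NLS and DNLS}, Int. Math. Res. Not. (2005).

\bibitem{Guo} S. Guo, \emph{On the 1D cubic nonlinear Schr\"odinger equation in an almost critical space}, J. Fourier Anal. Appl. \textbf{23} (2017).

\bibitem{HKVZ} S. Haque, R. Killip, M. Vi\c{s}an, and Y. Zhang, \emph{Global well-posedness and equicontinuity for mKdV in modulation spaces}, arXiv preprint, 2024.

\bibitem{HKV} B. Harrop-Griffiths, R. Killip, and M. Vi\c{s}an, \emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi \textbf{12} (2024).

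\bibitem{IMT} M. Ifrim, R. Martinez, and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS}, arXiv:2608.17156.

\bibitem{KPV} C. E. Kenig, G. Ponce, and L. Vega, \emph{On the ill-posedness of some canonical dispersive equations}, Duke Math. J. \textbf{106} (2001).

\bibitem{KV} R. Killip and M. Vi\c{s}an, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. \textbf{190} (2019).

\bibitem{KVZ} R. Killip, M. Vi\c{s}an, and X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. \textbf{28} (2018).

\bibitem{KT07} H. Koch and D. Tataru, \emph{A priori bounds for the 1D cubic NLS in negative Sobolev spaces}, Int. Math. Res. Not. (2007).

\bibitem{KT12} H. Koch and D. Tataru, \emph{Energy and local energy bounds for the 1-d cubic NLS equation in $H^{-1/4}$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{29} (2012).

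\bibitem{KT18} H. Koch and D. Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. \textbf{167} (2018).

\bibitem{KTz} H. Koch and N. Tzvetkov, \emph{On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003).

\bibitem{Shan} M. Shan, \emph{Global attractors for the weakly damped forced periodic KdV equation in $H^{-1}$}, arXiv:2611.40485.

\bibitem{Tsutsumi} Y. Tsutsumi, \emph{$L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups}, Funkcial. Ekvac. \textbf{30} (1987).

\bibitem{ZS} V. E. Zakharov and A. B. Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Physics JETP \textbf{34} (1972).

\end{thebibliography}

\end{document}
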